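\documentclass{article}
\usepackage[left=3cm, right=3cm, top=2cm, bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\detour}{detour}

\title{Almost Optimal Distance Preservers for Arbitrary Edge Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{distance preserver} is a subgraph that keeps the exact distance between each of $p$ given demand pairs.
We determine the exponent of its worst-case size in undirected graphs with arbitrary positive real edge weights.
For every $\eps>0$, any $p$ demand pairs in such a graph on $n$ nodes have a distance preserver on $O_\eps(n^{2/3+\eps}p^{2/3}+n)$ edges.
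Up to the factor $n^\eps$, this matches the 2006 lower bound of Coppersmith and Elkin for every $p$.

The same method gives $O_\eps(n^{4/5+\eps}p^{3/5}+n)$ edges in directed graphs, again with arbitrary weights.
Both bounds are polynomially better than anything that follows from consistent tiebreaking alone, which answers a question of Hoppenworth, Xu and Xu.
The proof develops a substitute for the crossing of two lines that makes sense in every weighted graph, and it can be read as a Szemer\'edi--Trotter theorem for shortest paths.
\end{abstract}

\section{Introduction}

How many edges can a few shortest paths force a graph to keep?
For straight lines through a point set in the plane, the answer is the Szemer\'edi--Trotter theorem \cite{ST83}.
A general weighted graph has no planarity, dimension or algebraic structure, so one might expect its shortest paths to form much denser patterns.
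We show that in undirected graphs they cannot.
The question is usually phrased in terms of the following object.

\begin{definition}[Distance Preservers \cite{CE06}]
Let $G=(V,E)$ be a graph and let $P\subseteq V\times V$ be a set of demand pairs.
A \emph{distance preserver} of $G,P$ is a subgraph $H$ in which $\dist_H(s,t)=\dist_G(s,t)$ for every $(s,t)\in P$.
\end{definition}

Throughout, $n=|V|$ and $p=|P|$, and edge weights are arbitrary positive reals unless stated otherwise.

\subsection{Undirected Graphs}

Coppersmith and Elkin \cite{CE06} proved that $O(\min\{n+n^{1/2}p,\ np^{1/2}\})$ edges always suffice in undirected graphs.
They also showed that $\Omega(n^{2/3}p^{2/3}+n)$ edges are sometimes necessary, using extremal point--line configurations.
At $p=n$, these bounds are $n^{3/2}$ and $n^{4/3}$.

Their upper bound uses only \emph{consistency}: ties can be broken so that two paths which both visit $u$ and later $v$ agree in between.
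Bodwin and Vassilevska Williams \cite{BV21} showed that consistency can give nothing better.
For \emph{unweighted} graphs they went past this barrier, obtaining $O(n^{2/3}p^{2/3}+np^{1/3})$ edges, and they conjectured that $O(n^{2/3}p^{2/3}+n)$ is enough.
Chen, Chen, Tan and Yang \cite{CCTY26} recently obtained $O(n^{8/9}p^{4/9})$ edges for $n^{1/2}\le p\le n$, also in unweighted graphs.
These arguments apply the pigeonhole principle to differences of distances, which take few values when all weights are $1$.
Weights cannot be assumed to be small, since some systems of shortest paths need weights of exponential range \cite{BBW24}.
For weighted graphs, Hoppenworth, Xu and Xu \cite[Open Question 1]{HXX25} asked whether consistency can be beaten at all.

Our main result shows that the lower bound of \cite{CE06} has the right exponents.

\begin{theorem}\label{thm:undir}
For every $\eps>0$, any $p$ demand pairs in an $n$-node undirected weighted graph have a distance preserver on $O_\eps(n^{2/3+\eps}p^{2/3}+n)$ edges.
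\end{theorem}

The bound has no dependence on the weights.
It also holds in weighted DAGs, because the worst-case preserver size for DAGs is at most that for undirected graphs \cite{HXX25}.
We have not removed the factor $n^\eps$, but we expect that the conjecture of \cite{BV21} extends to all weights.

\begin{conjecture}
Theorem \ref{thm:undir} holds with $\eps=0$.
\end{conjecture}

\subsection{Directed Graphs}

In directed graphs, two shortest paths can meet many times in opposite orders, and the known bounds are weaker.
Consistency gives $O(np^{1/2})$ edges \cite{CE06} and $O(n+n^{2/3}p)$ edges \cite{Bod21}, and this is again the limit of consistency \cite{BHT23}.
For unweighted directed graphs, the bound $\widetilde O(n^{5/6}p^{2/3}+n)$ is proved in \cite{HXX25}.
We improve polynomially on all three bounds whenever $n^{1/3+\Omega(1)}\le p\le n^{2-\Omega(1)}$.

\begin{theorem}\label{thm:dir}
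For every $\eps>0$, any $p$ demand pairs in an $n$-node directed weighted graph have a distance preserver on $O_\eps(n^{4/5+\eps}p^{3/5}+n)$ edges.
\end{theorem}

At $p=n$ this lowers the exponent from $3/2$ to $7/5$.
Applying the directed-to-undirected reduction of \cite{HXX25} to Theorem \ref{thm:undir} would leave it at $3/2$.
The best lower bound in directed graphs is still $\Omega(n^{2/3}p^{2/3}+n)$, and we do not know whether Theorem \ref{thm:dir} is tight.

\paragraph{Technical Overview.}
Suppose the demand paths cover $m$ edges, and let $D=m/n$.
In Sz\'ekely's proof of the Szemer\'edi--Trotter theorem \cite{Sze97}, planarity forces $\Omega(mD^2)$ crossings, while two lines cross at most once.
Hence $mD^2=O(p^2)$.
We follow this outline with a different notion of crossing.

We divide the nodes into nested \emph{cells}.
Roughly, one path \emph{marks} another in a cell if the second path fails to be parallel to the first there, by an amount at least comparable to the cost of a detour from the first path to the second.
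Parallelism is measured by potential functions.
The triangle inequality shows that two paths travelling in the same direction have only polylogarithmically many marks (Section \ref{sec:marks}).

The main work is to find many marks (Section \ref{sec:count}).
If $m$ is too large, there is a lowest cell in which a set of paths is \emph{crowded}, meaning denser than the Szemer\'edi--Trotter bound allows.
Among all subfamilies of these paths of a fixed size, we take the one that is closest to parallel.
Counting triangles in this subfamily yields a path with cheap detours to many nodes, and these nodes form a tube around it.
Since no smaller cell is crowded, the tube meets far more paths than the subfamily contains.
If few of them were marked, the rest would contain a subfamily that is even closer to parallel, a contradiction.
This extremal choice takes the place of any pigeonholing over the weights.

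In directed graphs, two paths may have many marks in opposite orders.
Among three paths, however, two must travel in the same direction.
Counting triples gives $mD^4\le p^3n^{o(1)}$, which is Theorem \ref{thm:dir}.

Some of our tools are borrowed.
The triangle count is in the spirit of the bounds for reachability preservers and bridge-free path systems in \cite{AB24,BHT23}.
The cells come from ball growing with exponential radii \cite{Bar96}, as adapted to directed graphs in \cite{BNW22}.
Potentials are the usual tool for reweighting shortest paths \cite{Joh77}, and our regularization step is standard dyadic pigeonholing.

\section{Decomposing the Demand Paths}

Until the end of the paper, $G$ may be directed or undirected.
Fix an integer $c\ge4$, and set
$$h:=c^5,\qquad b:=n^{1/c^6},\qquad B:=b^c=n^{1/h},\qquad N:=b^h=B^{c^4}=n^{1/c}.$$
We write $x\lesssim y$ if $x\le y\cdot(\log n)^{O_c(1)}$.
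The number of such estimates that we chain together is always bounded in terms of $c$.
We assume that $n$ is large in terms of $c$, so that $b$ exceeds all of the hidden factors.

\subsection{Lines and Incidences}

Discard the demand pairs at distance $0$ or $\infty$.
Add all missing edges to $G$ with a very large weight, so that all distances are finite.
Then perturb the weights so that shortest paths are unique.
For a small enough perturbation, the shortest path of each demand pair is also a shortest path in the original graph.
So the union of these \emph{demand paths} is a distance preserver, and our task is to bound its number of edges $m$.
From now on, $\dist$ refers to the modified graph.

Orient each demand path from its source to its target.
Let each of the $m$ edges be \emph{owned} by one demand path that uses it.
The \emph{line} of a demand path is the sequence of heads of the edges it owns.
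We use the same letter for a line and its path.
An \emph{incidence} is a pair $(\pi,v)$ where $v$ is a node of the line $\pi$, so there are $m$ incidences.
Uniqueness of shortest paths gives:
\begin{equation}\label{eq:own}
\text{if $u$ precedes $v$ on the line $\pi$, then the last edge of the shortest $u\leadsto v$ path is owned by $\pi$.}
\end{equation}
In particular, $u$ precedes $v$ on at most one line.

\subsection{Cells}

We first build nested partitions of the nodes such that, after some incidences are discarded, each line visits each part in a single stretch.

\begin{lemma}[Balanced Cuts]\label{lem:cut}
For every $X\subseteq V$ with $|X|\ge2$, there is a random set $Z\subseteq V$ such that:
\begin{itemize}
\item always $|X|/16\le|X\cap Z|\le15|X|/16$, and
\item each fixed shortest path has, in expectation, $O(\log n)$ edges with exactly one endpoint in $Z$.
\end{itemize}
\end{lemma}
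\begin{proof}
Let $C(x,r):=\{v \mid \dist(x,v)\le r\text{ and }\dist(v,x)\le r\}$.
Choose $x_0\in X$ and $\Delta$ with $|C(x_0,\Delta)\cap X|>3|X|/4$, so that $\Delta$ is as small as possible.
Then $\Delta>0$.
By minimality, for each $x\in X$, either the out-ball or the in-ball of radius $\Delta/2$ around $x$ contains at most $7|X|/8$ nodes of $X$.
Reversing all edges if necessary, we may assume that this holds for the out-balls of at least $3|X|/8$ nodes $x_1,x_2,\dots$ of $C(x_0,\Delta)\cap X$.

Choose $r$ uniformly from $[\Delta,2\Delta]$, and independently choose exponential variables $r_1,r_2,\dots$ of rate $2\ln(2n)/\Delta$.
Let $A$ be the union of the out-balls of radius $r_j$ around $x_j$ for $j=1,\dots,t$, and let $Z:=A\cap C(x_0,r)$.
Here $t$ is the least index for which $|Z\cap X|\ge|X|/16$.
It exists because every $x_j$ lies in $C(x_0,r)$.
With probability at least $1/2$, all $r_j$ are at most $\Delta/2$, and in that event $|Z\cap X|\le|X|/16+7|X|/8$.
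We condition on this event.
This at most doubles expectations, so it suffices to bound the number of cut edges before conditioning.

Fix a shortest path.
Its subpath between its first and last nodes in $C(x_0,2\Delta)$ has length at most $4\Delta$, and at most two edges outside this subpath touch $Z$.
An edge $(u,v)$ of weight $w$ leaves the out-ball of radius $r$ around $x_0$ with probability at most $w/\Delta$, and it enters the corresponding in-ball with probability at most $w/\Delta$.
It leaves $A$ only if the first ball in the list that contains $u$ misses $v$.
By memorylessness, this has probability $O(w\log n/\Delta)$.
A path enters and leaves any set equally often, up to one.
Since $Z$ is the intersection of these three sets, summing over the subpath proves the lemma.
\end{proof}

\begin{lemma}[Cells]\label{lem:cells}
There are nested partitions of $V$ into \emph{cells} of levels $0,\dots,h$, and a set of $\gtrsim m$ incidences, such that:
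\begin{itemize}
\item (Branching) The cells of level $0$ are single nodes, the cell of level $h$ is $V$, and each cell of level $k\ge1$ contains at most $16B$ cells of level $k-1$.
\item (Contiguity) For each line $\pi$ and cell $X$, the chosen incidences of $\pi$ in $X$ lie on one subpath of $\pi$ that stays inside $X$.
\end{itemize}
\end{lemma}
\begin{proof}
Split $V$ recursively by Lemma \ref{lem:cut}, obtaining a binary tree of sets of depth $O(\log n)$.
Let $\chi_X(\pi)$ be the number of edges of the path $\pi$ that are cut by the set $Z$ used to split $X$.
At each $X$, fix an outcome in which the average of $\chi_X(\pi)$, over the incidences $(\pi,v)$ with $v\in X$, is $O(\log n)$.
Then at least half of all incidences $(\pi,v)$ satisfy $\sum_{X\ni v}\chi_X(\pi)=O(\log^2n)$.
Discard the others.

Each set $Y$ in the tree is an intersection of the sets $Z$ used at its proper ancestors, or their complements.
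So if $\pi$ still has an incidence in $Y$, then its path meets $Y$ in $O(\log^2n)$ maximal subpaths.

Let the cells of level $k$ be the maximal sets in the tree of size at most $B^k$.
They have size at least $B^k/16$, which gives the branching property.
For $k=1,\dots,h$ in turn, and for each line and level-$k$ cell, keep only the maximal subpath that carries the most surviving incidences.
Each level loses a factor $O(\log^2n)$.
\end{proof}

Let $S$ be a set of incidences.
The \emph{nodes} and \emph{lines} of $S$ are those that occur in it, and $p(S)$ is the number of its lines.
The \emph{degree} of a node is its number of incidences in $S$.
A \emph{$k$-block} of $S$ is a nonempty set consisting of all incidences of $S$ on one line in one level-$k$ cell.
We view a block as a sequence of nodes.
Let $d(S)$ be the least degree of a node of $S$, and let $q_k(S)$ be the least size of a $k$-block.

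Put $\tau:=(1+\log_2n)^{h+1}$ and $\Gamma:=4(h+1)\tau$.
A nonempty set $S$ is \emph{regular} if all degrees are at most $\Gamma d(S)$ and, for each $k$, all $k$-blocks have size at most $\Gamma q_k(S)$.

\begin{lemma}[Regularization]\label{lem:reg}
Every nonempty set $S$ of incidences has a regular subset $S'$ with $|S'|\ge|S|/\Gamma$.
Moreover, $d(S')$ is at least $\Gamma^{-2}$ times the average degree of $S$, and $q_k(S')$ is at least $\Gamma^{-2}$ times the average size of a $k$-block of $S$.
\end{lemma}
\begin{proof}
Consider $h+1$ partitions of $S$: the partition by nodes, and the partitions into $k$-blocks for $1\le k\le h$.
Every part has size at most $n$.
The \emph{type} of an incidence is $(t_0,\dots,t_h)$ if its part in the $j$th partition has size in $[2^{t_j},2^{t_j+1})$.
Keep the incidences of the most common type, of which there are at least $|S|/\tau$.
They meet at most $|S|/2^{t_j}$ parts of the $j$th partition.

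Now, as long as some part of the $j$th partition, for some $j$, has a positive number of surviving incidences that is less than $2^{t_j}/(2(h+1)\tau)$, delete those incidences.
This deletes at most $|S|/(2\tau)$ incidences in total, and what remains is regular.
In each partition the average part size has dropped by a factor of at most $\Gamma$, and the smallest part is within a factor $\Gamma$ of the new average.
\end{proof}

We call $S'$ a \emph{regularization} of $S$.
Let $S_0$ be a regularization of the set from Lemma \ref{lem:cells}, and write $D:=d(S_0)$ and $Q_k:=q_k(S_0)$.
Then
\begin{equation}\label{eq:S0}
|S_0|\gtrsim m,\qquad D\gtrsim m/n,\qquad Q_h\gtrsim m/p.
\end{equation}
Until the final step we assume that
\begin{equation}\label{eq:dense}
D\ge N^3,\qquad Q_h\ge N,\qquad Q_hD^2\ge N^7p.
\end{equation}
If any of these fails, then \eqref{eq:S0} will already give the bounds we want.

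\subsection{Crowded Sets}

In the plane, a configuration with $D$ lines through each point and $q$ points on each line needs $\Omega(qD^2)$ lines, once $D$ and $q$ are large.
We now name the sets that violate this bound by a wide margin.
Let $\theta_k:=b^{k-h-1}$.

\begin{definition}[Crowded Sets]
A regular set $S\subseteq S_0$ whose nodes lie in one level-$k$ cell is \emph{$k$-crowded} if
$$d(S)\ge\theta_kD,\qquad q_k(S)\ge\max\{2,\theta_kQ_k\},\qquad p(S)\le q_k(S)D^2/N^6.$$
It is \emph{minimal} if none of its subsets is $k'$-crowded for any $k'<k$.
\end{definition}

The thresholds $\theta_k$ become weaker by a factor $b$ with each step down in level.
This will let us apply minimality to subsets whose degrees are much smaller than those of $S$.

Let $S$ be a minimal $i$-crowded set.
We abbreviate
$$d:=d(S),\qquad q_k:=q_k(S),\qquad \ell:=q_i,\qquad L:=p(S),\qquad g_k:=q_kD^2/N^6.$$
Since $q_0=1$, we have $i\ge1$ and hence $\theta_i\ge1/N$.
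By the branching property and regularity, $q_{k-1}\le q_k\lesssim Bq_{k-1}$.
Together with $L\le g_i$, this gives
\begin{equation}\label{eq:g}
g_{k-1}\gtrsim g_k/B,\qquad g_k\ge Lq_k/\ell\gtrsim B^{k-i}L\qquad(1\le k\le i).
\end{equation}

The set $S$ has $\lesssim L\ell/d$ nodes.
Its lines contain at least $L\binom{\ell}{2}$ ordered pairs of nodes, and these are distinct by \eqref{eq:own}.
Hence $L\gtrsim d^2\ge D^2/N^2$, and comparing with $L\le g_i$ gives $\ell\gtrsim N^4$.
Let $k_0$ be the least level with $q_{k_0}\ge b$.
Then $q_{k_0}\lesssim B^2$, so $B^{i-k_0}\gtrsim N^4/B^2$, and therefore
\begin{equation}\label{eq:k0}
i-k_0\ge4c^4-2.
\end{equation}

\begin{lemma}[Growth]\label{lem:growth}
Let $k_0\le k<i$, and let $T\subseteq S$ be nonempty with all of its nodes in one level-$k$ cell.
Suppose that $T$ has average degree $\gtrsim b^{k+1-i}d$ and average $k$-block size $\gtrsim q_k$.
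Then $p(T)\gtrsim g_k$.
\end{lemma}
\begin{proof}
An $i$-block of $S_0$ contains $\lesssim Q_i/Q_k$ of the $k$-blocks of $S_0$.
So $\ell\lesssim q_kQ_i/Q_k$, which gives $q_k\gtrsim\theta_iQ_k\ge b\theta_kQ_k$.
We also have $q_k\ge b$.
A regularization $T'$ of $T$ therefore satisfies
$$d(T')\gtrsim b^{k+1-i}\theta_iD=b\theta_kD\qquad\text{and}\qquad q_k(T')\gtrsim q_k\gtrsim b\max\{1,\theta_kQ_k\}.$$
The spare factor $b$ absorbs the hidden factors, so $T'$ meets the first two conditions for being $k$-crowded.
Since $S$ is minimal, $T'$ fails the third.
Thus $p(T)\ge p(T')>q_k(T')D^2/N^6\gtrsim g_k$.
\end{proof}

Applying the lemma to the part of $S$ in one cell of level $i-1$, we get
\begin{equation}\label{eq:L}
L\gtrsim g_{i-1}\gtrsim\frac{Q_iD^2}{BN^7}.
\end{equation}

\section{Marks}\label{sec:marks}

We now define our substitute for crossings.
A \emph{potential} is a function $f:V\to\mathbb R$ such that
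$$\slack_f(u,v):=\dist(u,v)-f(v)+f(u)\ge0\qquad\text{for all }u,v.$$
For example, $\dist(s,\cdot)$ and $-\dist(\cdot,t)$ are potentials.
In an undirected graph, the negative of a potential is also a potential.
Slack obeys the triangle inequality, and it is additive along shortest paths.
We think of paths as nearly parallel when they have small slack for the same potential.

Write $\pi[X]$ for the block of $S_0$ on the line $\pi$ in the cell $X$, when it exists.
If its first and last nodes are $x$ and $y$, we define
$$\slack_f(\pi[X]):=\slack_f(x,y),\qquad \detour_{\pi[X]}(v):=\dist(x,v)+\dist(v,y)-\dist(x,y).$$

Each block also receives a \emph{list} of $O(\log n)$ potentials, as follows.
Number the blocks of $\pi$ at the level of $X$ by $0,1,2,\dots$, in their order along $\pi$.
Consider each dyadic interval $[j2^r,(j+1)2^r)$ with $0\le r\le\lceil\log_2n\rceil$ that contains the number of $\pi[X]$.
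Let $s$ and $t$ be the first and last nodes among all blocks numbered in this interval, and put $\dist(s,\cdot)$ and $-\dist(\cdot,t)$ on the list of $\pi[X]$.
Each of these potentials gives $\pi[X]$ slack $0$.
If $G$ is undirected, we also put their negatives on the list.

\begin{definition}[Marks]
Let $\pi\ne\pi'$ be lines that both have a block in the cell $X$, and let
$$\mu_X(\pi,\pi'):=\min_{v\in\pi'[X]}\detour_{\pi[X]}(v).$$
We say that $\pi$ \emph{marks} $\pi'$ in $X$ if $\slack_f(\pi'[X])>\mu_X(\pi,\pi')/10$ for every $f$ on the list of $\pi[X]$.
\end{definition}

We will use the Erd\H{o}s--Szekeres theorem \cite{ES35}: every sequence of $r$ reals has a monotone subsequence of length at least $\sqrt r$.

\begin{lemma}[Few Marks in Order]\label{lem:order}
Suppose that $\pi$ marks $\pi'$ in $r$ cells of one level, and that the two lines visit these cells in the same order.
Then $r=O(\log^2n)$.
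If $G$ is undirected, the same holds when the two orders are opposite.
\end{lemma}
\begin{proof}
Pass to at least $\sqrt r$ of the cells along which $\mu_X(\pi,\pi')$ is monotone.
Suppose first that it is nondecreasing, and let $X_0$ be the first of these cells.
The block numbers after that of $\pi[X_0]$ are covered by $O(\log n)$ dyadic intervals that avoid it.
It suffices to show that each such interval accounts for at most $20$ of our cells.

Suppose instead that one of them accounts for $X_1,\dots,X_{21}$, in this order.
Let $s$ be the first node of the blocks in this interval.
Then $f:=\dist(s,\cdot)$ is on the lists of $\pi[X_1],\dots,\pi[X_{21}]$.
Let $x_j,y_j$ be the first and last nodes of $\pi[X_j]$, let $\mu_j:=\mu_{X_j}(\pi,\pi')$, and let $v_j\in\pi'[X_j]$ attain this minimum.
Let $z$ be the last node of $\pi'$.
The nodes $x_0,y_0,s,x_1,y_1$ lie on $\pi$ in this order, and the nodes $v_0,v_1,z$ lie on $\pi'$ in this order.
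So the triangle inequality gives
\begin{align*}
\dist(v_0,v_1)+\dist(v_1,z)&\le\dist(v_0,y_0)+\dist(y_0,s)+\dist(s,z),\\
\dist(s,v_1)&\le\dist(s,x_1)+\dist(x_1,v_1),\\
\dist(x_0,y_0)+\dist(y_0,s)+\dist(s,x_1)+\dist(x_1,y_1)&\le\dist(x_0,v_0)+\dist(v_0,v_1)+\dist(v_1,y_1).
\end{align*}
Adding these and cancelling, we get
$$\slack_f(v_1,z)=\dist(v_1,z)-\dist(s,z)+\dist(s,v_1)\le\mu_0+\mu_1\le2\mu_1.$$
But the twenty blocks $\pi'[X_2],\dots,\pi'[X_{21}]$ lie on disjoint subpaths between $v_1$ and $z$, and each has slack greater than $\mu_1/10$.
This is a contradiction.

If $\mu_X(\pi,\pi')$ is nonincreasing, we reverse all edges and argue in the same way, now with the potentials $-\dist(\cdot,t)$.
Finally, suppose $G$ is undirected and the orders are opposite.
The reversal of $\pi'$ is a shortest path, and its slack for $f$ equals the slack of $\pi'$ for $-f$.
The lists are closed under negation, so the argument applies to this reversal.
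\end{proof}

A \emph{marked pair} in $X$ is an ordered pair $(\pi_1,\pi_2)$ such that $\pi_1$ marks $\pi_2$ in $X$.
A \emph{marked triple} in $X$ is a triple $(\pi_1,\pi_2,\pi_3)$ such that $(\pi_1,\pi_2)$, $(\pi_1,\pi_3)$ and $(\pi_2,\pi_3)$ are all marked pairs in $X$.
Let $M_2$ and $M_3$ be the numbers of marked pairs and marked triples, summed over all cells.

\begin{lemma}[Upper Bound on Marks]\label{lem:upper}
We have $M_3\lesssim p^3$.
If $G$ is undirected, then also $M_2\lesssim p^2$.
\end{lemma}
\begin{proof}
Suppose a triple is marked in $r$ cells of one level.
By two applications of the Erd\H{o}s--Szekeres theorem, there are at least $r^{1/4}$ of these cells that each of $\pi_2,\pi_3$ visits either in the order of $\pi_1$ or in the opposite order.
Two of the three lines then visit them in the same order, so $r=O(\log^8n)$ by Lemma \ref{lem:order}.
Similarly, if $G$ is undirected, then a pair is marked in $O(\log^4n)$ cells of each level.
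\end{proof}

\section{Finding Many Marks}\label{sec:count}

Let $S$ be a minimal $i$-crowded set, contained in the level-$i$ cell $X$.
We keep the notation $d,q_k,\ell,L,g_k,k_0$ from above.
The central step of the paper is that marks are dense in every large family of lines of $S$.

\begin{lemma}[Dense Marks]\label{lem:main}
Let $1\le a\le3c^2$ be an integer, and let $\mathcal A$ be a set of at least $B^{-a}L$ lines of $S$.
Then some line of $\mathcal A$ marks at least $B^{-2c^2a}L$ lines of $\mathcal A$ in $X$.
\end{lemma}

The proof occupies the next three subsections, in which we assume that $\mathcal A$ is a counterexample.
Set
$$\sigma:=B^{-ca-2},\qquad k_1:=i-c(ca+2)-1,\qquad k_2:=i-ca-1.$$
Since $c\ge4$, we have $\sigma\ge1/N$, and \eqref{eq:k0} gives $k_0\le k_1\le k_2<i$.
Also $\sigma L\ge1$, because $L\ge d\ge N^2$.
As $2c^2a\ge c^2a+2c+2$, our assumption implies that
\begin{equation}\label{eq:few}
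\text{each line of $\mathcal A$ marks fewer than $B^{k_1-i-1}L$ lines of $\mathcal A$ in $X$.}
\end{equation}
Note that $B^{k_1-i-1}L\le\sigma L$.

\subsection{The Most Parallel Subfamily}

Let $S'$ be a regularization of the set of incidences of $S$ on the lines of $\mathcal A$.
Recall that $S$ has $\lesssim L\ell/d$ nodes.
By Lemma \ref{lem:reg},
$$d(S')\gtrsim B^{-a}d,\qquad q_k(S')\gtrsim q_k\ \text{ for all }k,\qquad p(S')\gtrsim B^{-a}L.$$
In particular, $S'$ has at least $\lceil\sigma L\rceil$ lines.

Choose a potential $f$ and a set $\mathcal F$ of exactly $\lceil\sigma L\rceil$ lines of $S'$ so as to minimize
$$\lambda:=\max_{\pi\in\mathcal F}\slack_f(\pi[X]).$$
The minimum is attained, since the potentials that vanish at a fixed node form a compact set.
Let $T$ be a regularization of the set of incidences of $S'$ on the lines of $\mathcal F$, and write $d_T:=d(T)$.
As before,
$$d_T\gtrsim\sigma d\ge D/N^2\ge N,\qquad q_k(T)\gtrsim q_k\ \text{ for all }k.$$
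The set $T$ is still dense enough to contain many triangles, and each triangle gives a cheap detour.

\begin{lemma}[Seeds]\label{lem:seeds}
We have $\lambda>0$.
Moreover, some line $\pi\in\mathcal F$ has $\gtrsim\ell$ nodes in $T$, called \emph{seeds}, with the following property.
The level-$k_0$ cell of each seed contains at least $d_T/8$ nodes $u$ of $T$ with $\detour_{\pi[X]}(u)\le2\lambda$.
\end{lemma}
\begin{proof}
In this proof, all lines are restricted to their incidences in $T$.
Consider the triples $(\pi,v,\pi')$ in which $\pi\ne\pi'$ are lines through $v$, and at least a third of the nodes of $\pi$ precede $v$.
There are at least $|T|(d_T-1)/2$ such triples.
Call one \emph{good} if both of the following hold:
\begin{enumerate}
\item The node $v$ is not the first node of its $k_0$-block on $\pi'$.
\item There are nodes $s$ before $v$ on $\pi$, and $w$ before $v$ on $\pi'$, such that $s$ precedes $w$ on some line.
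\end{enumerate}

Since $q_{k_0}(T)\gtrsim b$, the first condition fails for $\lesssim|T|d_T/b$ triples.
Suppose the second condition fails, and let $s$ be any of the $\gtrsim\ell$ nodes before $v$ on $\pi$.
Then $v$ is the first node of $\pi'$ that follows $s$ on some line.
So the pair $(s,\pi')$ determines $v$, and by \eqref{eq:own} it also determines $\pi$.
There are at most $|T|/d_T$ choices of $s$ and at most $L$ choices of $\pi'$.
The number of triples that fail the second condition is therefore
$$\lesssim\frac{|T|}{d_T}\cdot\frac{L}{\ell}\le\frac{|T|}{d_T}\cdot\frac{D^2}{N^6}\lesssim\frac{|T|d_T}{N^2}.$$
It follows that at least $|T|d_T/4$ triples are good.

For a good triple, consider the walk $s\leadsto w\leadsto v$.
Each of its two parts is a stretch of a path of $\mathcal F$ within its block in $X$, so the walk has length at most
$$f(v)-f(s)+2\lambda\le\dist(s,v)+2\lambda.$$
By \eqref{eq:own}, its last edge is owned by $\pi'$, whereas the last edge of the unique shortest $s\leadsto v$ path is owned by $\pi$.
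Hence the walk is longer than $\dist(s,v)$, and so $\lambda>0$.
The walk passes through the predecessor $u$ of $v$ on $\pi'$, so $\detour_{\pi[X]}(u)\le2\lambda$.
By the first condition and contiguity, $u$ lies in the level-$k_0$ cell of $v$.
For fixed $v$, different lines $\pi'$ give different nodes $u$, again by \eqref{eq:own}.

Each incidence $(\pi,v)$ extends to at most $\Gamma d_T$ triples.
So at least $|T|/(8\Gamma)$ incidences each extend to at least $d_T/8$ good triples.
On some line $\pi$, these make up at least a $1/(8\Gamma)$ fraction of the incidences, and we take their nodes as the seeds.
\end{proof}

\subsection{The Tube}

Fix the line $\pi$ given by Lemma \ref{lem:seeds}, and abbreviate $\detour:=\detour_{\pi[X]}$.
Call a line of $S'$ \emph{tame} if it belongs to $\mathcal F$ or is not marked by $\pi$ in $X$.
Given a set $U\subseteq X$, call a block of $S_0$ inside $X$ \emph{broken} if its line is tame and it has nodes both inside and outside $U$.

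\begin{lemma}[Tube]\label{lem:tube}
There is a set $U\subseteq X$, containing every $u\in X$ with $\detour(u)\le2\lambda$, such that:
\begin{itemize}
\item (Few Lines) Only $\lesssim\sigma L$ lines have an incidence of $S'$ in $U$.
\item (Few Breaks) For each $k\le i$, only $\lesssim\sigma L$ of the $k$-blocks are broken.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\rho$ uniformly from $[2\lambda,4\lambda]$, and let $U:=\{u\in X\mid\detour(u)\le\rho\}$.
Call a tame line $\pi'$ \emph{near} if $\pi'[X]$ has a node with detour at most $4\lambda$.
The blocks of all other tame lines miss $U$.

A near line outside $\mathcal F$ is unmarked.
So its block in $X$ has slack at most $4\lambda/10<\lambda$ for one of the $O(\log n)$ potentials on the list of $\pi[X]$.
By the minimality of $\lambda$, each potential does this for fewer than $\lceil\sigma L\rceil$ lines of $S'$.
Hence there are $\lesssim\sigma L$ near lines.
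Together with \eqref{eq:few}, this proves the first property.

Now fix a near line $\pi'$, and let $x,y$ be the first and last nodes of $\pi[X]$.
There is a potential $f'$ with
$$\slack_{f'}(\pi'[X])\le\lambda\qquad\text{and}\qquad\slack_{f'}(x,y)\le\lambda.$$
If $\pi'\in\mathcal F$ we take $f'=f$, and otherwise we take the potential from the list.
When $G$ is undirected and this is one of the negated potentials, we first exchange the names $x$ and $y$, which does not change the detour function.
Put $\phi(u):=\slack_{f'}(x,u)$ and $\psi(u):=\slack_{f'}(u,y)$.
These functions are nonnegative, and
$$\phi(u)+\psi(u)=\detour(u)+\slack_{f'}(x,y).$$

Walk along $\pi'[X]$ from its first to its last node of detour at most $4\lambda$.
By the triangle inequality for slack, the increases of $\phi$ on this walk sum to at most $\lambda$.
Since $\phi$ starts at a value of at most $5\lambda$ and stays nonnegative, its total variation is at most $7\lambda$.
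Walking backwards gives the same bound for $\psi$.
So the detour function has total variation at most $14\lambda$ on this stretch.
In expectation over $\rho$, at most $14\lambda/(2\lambda)+2=9$ consecutive pairs of nodes of $\pi'[X]$ therefore have exactly one node in $U$.

Fix $\rho$ so that the total number of such pairs, over all near lines, is $\lesssim\sigma L$.
By contiguity, every broken block contains one of these pairs.
This proves the second property.
\end{proof}

\subsection{Growing the Tube}

We now show that the two properties of the tube are incompatible.
A tube with few breaks consists mostly of whole blocks, so Lemma \ref{lem:growth} forces it to meet more and more lines as we move up through the levels.
At low levels we count only the lines of $\mathcal F$, which are all tame.
Once the count is large enough to swamp the marked lines, we switch to all lines of $S'$.

\begin{proof}[Proof of Lemma \ref{lem:main}]
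There are $\gtrsim\ell$ seeds, and each level-$k$ cell contains $\lesssim q_k$ of them.
For a uniformly random seed, the expected number of broken $k$-blocks in its level-$k$ cell is thus $\lesssim\sigma Lq_k/\ell\le\sigma g_k$.
By Markov's inequality and a union bound over the levels, there is a seed whose cells $X_{k_0}\subseteq\dots\subseteq X_i=X$ satisfy
\begin{equation}\label{eq:broken}
\#\{\text{broken $k$-blocks in }X_k\}\lesssim\sigma g_k\lesssim g_{k-1}/B\qquad(k_0<k\le i).
\end{equation}
The last step uses \eqref{eq:g} and $\sigma\le B^{-2}$.

For $k_0\le k\le k_1$, let $T_k$ be the set of incidences of $T$ at the nodes of $U\cap X_k$.
For $k_1<k\le k_2$, let $T_k$ be the set of incidences of $S'$ at the nodes of $U\cap X_k$.
These sets increase with $k$.
In the first range, every node of $T_k$ has degree $\gtrsim\sigma d=b^{k_1+1-i}d$.
In the second range, every node has degree $\gtrsim B^{-a}d=b^{k_2+1-i}d$.
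So every $T_k$ satisfies the degree hypothesis of Lemma \ref{lem:growth}.
We prove by induction that
\begin{equation}\label{eq:ind}
p(T_k)\gtrsim g_k\qquad(k_0\le k\le k_2).
\end{equation}

For the base case, Lemma \ref{lem:seeds} shows that $T_{k_0}$ has at least $d_T/8$ nodes, each of degree at least $d_T$.
Each line contributes $\lesssim q_{k_0}$ incidences.
Since $q_{k_0}\le N$, we obtain
$$p(T_{k_0})\gtrsim\frac{d_T^2}{q_{k_0}}\gtrsim\frac{D^2}{N^4q_{k_0}}\ge g_{k_0}.$$

For the inductive step, we start from $p(T_k)\ge p(T_{k-1})\gtrsim g_{k-1}$.
By \eqref{eq:broken}, at most a quarter of the lines of $T_k$ have a broken $k$-block in $X_k$.
If $k\le k_1$, then all lines of $T_k$ are tame.
If $k>k_1$, then \eqref{eq:g} gives $p(T_k)\gtrsim B^{k_1-i}L$, so by \eqref{eq:few} at most a quarter of them are not tame.

In either case, at least half of the lines of $T_k$ are tame and have an unbroken $k$-block in $X_k$.
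Such a block meets $U$, so it lies entirely in $U$.
Each of these lines therefore contributes its whole $k$-block of $T$ or $S'$ to $T_k$, and this block has size $\gtrsim q_k$.
Hence $T_k$ has average $k$-block size $\gtrsim q_k$, and Lemma \ref{lem:growth} gives \eqref{eq:ind}.

Taking $k=k_2$ and using \eqref{eq:g}, we find that
$$p(T_{k_2})\gtrsim B^{-ca-1}L=B\sigma L.$$
All of these lines have an incidence of $S'$ in $U$.
This contradicts the first property in Lemma \ref{lem:tube}.
\end{proof}

\subsection{The Edge Bounds}

It remains to cover a constant fraction of $S_0$ by crowded sets and add up their marks.

\begin{lemma}[Lower Bound on Marks]\label{lem:lower}
Assuming \eqref{eq:dense}, we have $M_2\gtrsim mD^2/N^8$ and $M_3\gtrsim mD^4/N^{21}$.
\end{lemma}
\begin{proof}
Start with $S^*:=S_0$, and repeat the following round while $|S^*|\ge|S_0|/2$.
A regularization of $S^*$ has degrees $\gtrsim D$ and $h$-blocks of size $\gtrsim Q_h$, so it is $h$-crowded by \eqref{eq:dense}.
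Choose an $i$-crowded set $S\subseteq S^*$ with $i$ as small as possible.
Then $S$ is minimal.
Let $X$ be its level-$i$ cell, and let $L:=p(S)$.
Record all marked pairs and triples in $X$ among the lines of $S$.
Then remove from $S^*$ all incidences of these $L$ lines in $X$.

The round removes $\lesssim Q_iL$ incidences.
Marks are defined in terms of $S_0$, so they do not change between rounds.
Because of the removal, no pair or triple is recorded twice for the same cell.

We now count what one round records.
By Lemma \ref{lem:main} with $a=1$, all but at most $L/B$ lines of $S$ mark at least $B^{-2c^2}L$ lines of $S$.
Indeed, the exceptions would otherwise form a counterexample to that lemma.
So at least $B^{-2c^2}L^2/2$ pairs are recorded.

Let $\pi$ be any of these non-exceptional lines, and let $\mathcal A_\pi$ be the set of lines of $S$ that it marks.
By Lemma \ref{lem:main} with $a=3c^2$, all but at most $B^{-3c^2}L$ lines of $\mathcal A_\pi$ mark at least $B^{-6c^4}L=L/N^6$ lines of $\mathcal A_\pi$.
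So at least $B^{-2c^2}L^3/(4N^6)$ triples are recorded.

By \eqref{eq:L} and $B^{2c^2+2}\le N$, the numbers of pairs and triples recorded per removed incidence are respectively
$$\gtrsim\frac{L}{B^{2c^2}Q_i}\gtrsim\frac{D^2}{N^8}\qquad\text{and}\qquad\gtrsim\frac{L^2}{B^{2c^2}N^6Q_i}\gtrsim\frac{D^4}{N^{21}}.$$
The hidden factors are the same in every round.
The process removes at least $|S_0|/2\gtrsim m$ incidences, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:undir} and \ref{thm:dir}]
Choose $c\ge\max\{4,5/\eps\}$, so that $N^5\le n^\eps$.
If \eqref{eq:dense} fails, then \eqref{eq:S0} and $p\le n^2$ give
$$m\lesssim N^3n+Np+N^{7/3}n^{2/3}p^{2/3}\lesssim N^3\left(n+n^{2/3}p^{2/3}\right).$$
Otherwise, we combine Lemmas \ref{lem:upper} and \ref{lem:lower} with $D\gtrsim m/n$.
This gives
$$m^3\lesssim N^8n^2p^2\ \text{ if $G$ is undirected},\qquad\text{and}\qquad m^5\lesssim N^{21}n^4p^3\ \text{ in general}.$$
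Since $n^{2/3}p^{2/3}\le n^{4/5}p^{3/5}$, in all cases we have
$$m=O_\eps\left(n^\eps(n+n^{2/3}p^{2/3})\right)\ \text{ if $G$ is undirected},\qquad m=O_\eps\left(n^\eps(n+n^{4/5}p^{3/5})\right)\ \text{ in general}.$$

Finally, we remove the factor $n^\eps$ from the linear term.
In the undirected case, that term is dominated by the other when $p\ge n^{1/2}$, and for smaller $p$ the bound $O(n+n^{1/2}p)$ of \cite{CE06} is $O(n)$.
In the directed case, it is dominated when $p\ge n^{1/3}$, and for smaller $p$ the bound $O(n+n^{2/3}p)$ of \cite{Bod21} is $O(n)$.
\end{proof}

\end{document}
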